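\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\setlist[itemize]{label={$\blacktriangleright$}}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{const}[defi]{Construction}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{notat}[defi]{Notation}
\theoremstyle{plain}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lmm}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
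\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Topo}{\mathrm{Top}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\CE}{\mathit{CE}}
\newcommand{\Ba}{\mathbf{Ba}}
\newcommand{\Bt}{\mathbf{Bt}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bC}{\mathbf{C}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Automorphisms of the little discs operads\\ and topological cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Aut(E_V)$ be the space of derived automorphisms of the operad of little discs in a Euclidean space~$V$. We show that the first orthogonal derivative of the functor $V\mapsto B\Aut(E_V)$ is the integral topological cyclic homology of the sphere spectrum. The map from $B\Topo(V)$ induces the cyclotomic trace on first derivatives and an equivalence on all higher ones. In particular, we determine the homotopy groups of $\Aut(E_{n+1})/\Aut(E_n)$ in degrees $2\leq q\leq 2n-8$, for $n\geq 6$. The proof uses the operadic delooping of spaces of disc embeddings to relate operad maps of high codimension to concordances, and then descends to codimension zero.
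\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Automorphisms of the little discs operads as an orthogonal functor}

For a finite-dimensional inner product space $V$, let $E_V$ be the operad of little discs in $V$, and let $\Aut(E_V)$ be its space of derived automorphisms. We write $E_n$ when $V=\R^n$. The group $\Topo(V)$ of homeomorphisms of $V$ acts on the configuration spaces of $V$, and hence on $E_V$. This gives a map
\begin{equation}\label{eq:BtBa}
\Bt(V):=B\Topo(V)\longrightarrow B\Aut(E_V)=:\Ba(V).
\end{equation}
The two sides play parallel roles. By Morlet's theorem, $\Omega^{n+1}(\Topo(n)/O(n))$ is equivalent to the diffeomorphism group of the $n$-disc, $n\neq 4$. Replacing $\Topo(n)$ by $\Aut(E_n)$ gives the limit of the embedding calculus tower for this group~\cite{BW1,KK3}. Thus~\eqref{eq:BtBa} measures what embedding calculus sees in codimension zero, where it need not converge. Krannich and Kupers showed that~\eqref{eq:BtBa} is an equivalence only for $\dim V\leq 2$~\cite{KK1}.

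Both sides of~\eqref{eq:BtBa} are functors of $V$, so they have derivative spectra $\Theta_1,\Theta_2,\ldots$ in the sense of Weiss' orthogonal calculus~\cite{We}. The first derivative of a functor $G$ is the spectrum whose $n$-th space is the homotopy fiber of $G(\R^n)\to G(\R^{n+1})$. For $\Ba$ we denote this fiber by $\Aut(E_{n+1})/\Aut(E_n)$. The first derivative of $V\mapsto BO(V)$ is the sphere spectrum $\bS$. That of $\Bt$ is Waldhausen's $A(*)=K(\bS)$, which is one form of the stable parametrized $h$-cobordism theorem~\cite{WJR,WW}.

The corresponding question for $\Ba$ has been open. The low derivatives of $\Ba$, and the relation between embedding calculus and trace methods, are among the open problems discussed in Kupers' survey~\cite[Section~4]{Ku}. In this paper we determine the first derivative and identify all the higher ones with those of $\Bt$.

\subsection{The first derivative: Main Theorem~\ref{th:main1}}

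Let $\TC(\bS)$ be the integral topological cyclic homology of the sphere spectrum~\cite{DGM,NS}. Neither this spectrum nor the operads are completed or rationalized.

\begin{mainthm}\label{th:main1}
There are equivalences of spectra $\Theta_1\Bt\simeq K(\bS)$ and
\[
\Theta_1\Ba\simeq \TC(\bS),
\]
under which the map induced by~\eqref{eq:BtBa} is the cyclotomic trace. Moreover, for $n\geq 6$ the stabilization map
\[
\pi_q\bigl(\Aut(E_{n+1})/\Aut(E_n)\bigr)\longrightarrow \pi_{q-n}\TC(\bS)
\]
is an isomorphism in the range $2\leq q\leq 2n-8$.
\end{mainthm}

B\"okstedt, Hsiang, and Madsen computed that $\TC(\bS)$ becomes $\bS\vee\Sigma\mathbb{CP}^\infty_{-1}$ after completion at any prime~\cite{BHM}. The bottom cell of this spectrum has dimension $-1$, so the universal coefficient sequence gives the following consequence.

\begin{cor}
For $n\geq 7$ and any prime $p$, the group $\pi_q(\Aut(E_{n+1})/\Aut(E_n);\Z/p)$ is zero for $3\leq q\leq n-2$ and is $\Z/p$ for $q=n-1$. In particular, $B\Aut(E_n)\to B\Aut(E_{n+1})$ induces an isomorphism on $\pi_q(-;\Z/p)$ for $4\leq q\leq n-2$.
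\end{cor}

The closest earlier results are rational. Fresse, Turchin, and Willwacher described the automorphisms of the \emph{rationalized} little discs operads by graph complexes~\cite{FTW}. Randal-Williams related the loop order of the graphs to the orthogonal tower~\cite{RW}, and Krannich and Kupers studied the stabilization maps for the rationalized operads~\cite{KK2}. These descriptions do not see torsion. Also, the arity tower of $\Aut(E_n)$ has infinitely many layers contributing to each degree, so one cannot simply exchange rationalization with passing to automorphisms.

\subsection{Higher derivatives: Main Theorem~\ref{th:main2}}

The range in Main Theorem~\ref{th:main1} comes from a bound on the higher derivatives. We call a spectrum or a pointed space \emph{$m$-connective} if its homotopy groups vanish in degrees less than $m$.

\begin{mainthm}\label{th:main2}
For every $g\geq 2$, the map $\Theta_g\Bt\to\Theta_g\Ba$ is an equivalence, and both spectra are $(3-5g)$-connective.
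\end{mainthm}

Randal-Williams proposed that, rationally, $\Bt$ and its operadic analogue differ only in the first stage of the orthogonal tower~\cite{RW}; see~\cite[Section~4]{Ku} for the unrationalized version. Main Theorem~\ref{th:main2} proves the integral statement on the level of derivatives. Since the fibers of the cyclotomic trace for $\bS$ and for $\Z$ agree~\cite{DGM}, the two theorems combine as follows.

\begin{cor}
The homotopy fiber $V\mapsto\Aut(E_V)/\Topo(V)$ of~\eqref{eq:BtBa} has first derivative $\fib(K(\Z)\to\TC(\Z))$, and all its higher derivatives vanish.
\end{cor}

We do not identify the $O(1)$-action on $\Theta_1\Ba$. We also do not determine the zeroth derivative $\colim_n B\Aut(E_n)$, which is~\cite[Problem~4.8]{Ku}; see Remark~\ref{r:zeroth}.

\subsection{Delooping and descent to codimension zero}

Our starting point is the principle behind the paper of Ducoulombier and Turchin~\cite{DT}: the translations and rescalings of $\R^m$ are loop coordinates, so that spaces of operad maps deloop spaces of disc embeddings. For $m=1$ this is due to Dwyer and Hess~\cite{DH} and to Turchin~\cite{Tu}. For embeddings of discs of any dimension it was first proved by Boavida de Brito and Weiss~\cite{BW1}, whose form of the delooping map we use. The delooping is usually applied to compute embedding spaces. We apply it in the other direction, and naturally in both the source $V$ and the normal space $U$, to the functor
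\[
F(V,U)=\Map(E_V,E_{V\oplus U}).
\]
The delooping says nothing geometric about the case of interest $U=0$. However, $F(V,0)$ can be recovered from the Taylor tower in $U$, which depends only on large $U$. The proof has three steps.

\begin{itemize}
\item In Section~\ref{s:tower} we show that the layers of the Taylor tower in $U$ are polynomial in $V$, with explicit connectivity bounds.
\item In Section~\ref{s:conc} the delooping expresses the $V$-derivatives of $F(V,U)$ through concordances of $V\times U$ and of the complement $V\times(U\setminus 0)$. At $U=0$ the complement is empty, and one has to prove that its Taylor tower contributes nothing in the limit. For the higher derivatives this follows from the existence of the radial vector field on $U\setminus 0$.
\item For the first derivative the complement contributes the $A$-theory of the unit sphere $S(U)$, whose tower at $U=0$ does not vanish. In Section~\ref{s:TC} we show that the analogous tower for $\TC$ does. Relative $A$-theory and relative $\TC$ agree for large $U$, and this is how $\TC(\bS)$ appears.
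\end{itemize}

In codimension at least three, the relation between embedding spaces and relative $A$-theory is well established; see~\cite{G1,WW} and the work of Mu\~noz-Ech\'aniz~\cite{ME}. The stability theorem of Goodwillie, Krannich, and Kupers~\cite{GKK} is a precursor of our first step, and orthogonal calculus in the normal direction was used by Arone, Lambrechts, and Voli\'c~\cite{ALV}. The stabilization formula of Section~\ref{s:conc} is a form of the polar stabilization of~\cite{Ig,GIMM}.

\section{Homotopy theory}\label{s:ht}

This section fixes notation and states the results that we quote. Functors, limits, colimits, fibers, and mapping spaces are understood in the derived sense, and group actions are Borel actions. Spaces of smooth maps are simplicial sets of smooth families, with supports and bounds uniform on each simplex.

\subsection{Orthogonal calculus}\label{ss:oc}

Let $\calJ$ be the topological category of finite-dimensional inner product spaces and linear isometric embeddings. We write $v=\dim V$, $u=\dim U$, and $nV=\R^n\otimes V$. We denote the unit sphere of $V$ by $S(V)$ and its one-point compactification by $S^V$. The inclusion $S^0\to S^V$ is the \emph{Euler class}. A functor $G$ from $\calJ$ to pointed spaces or to spectra has a Taylor tower $T_nG$ with the following properties~\cite{We}.

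\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} $T_n$ is left adjoint to the inclusion of the polynomial functors of degree $\leq n$, which are closed under limits. It preserves finite limits and filtered colimits, and so all colimits in the case of spectra. It depends only on the values of $G$ in large dimensions. A natural map that is $((n+1)v-c)$-connected for all large $v$ and some constant $c$ induces an equivalence on $T_n$.

\item\label{O2} For $n\geq1$ the layer $D_nG=\fib(T_nG\to T_{n-1}G)$ is naturally
$V\mapsto\Omega^\infty(S^{nV}\wedge\Theta_nG)_{hO(n)}$,
where $\Omega^\infty$ is omitted for spectra. Functors of this form are called homogeneous of degree $n$. The functor $\Theta_n$ preserves finite limits and filtered colimits.

\item\label{O3} $\Theta_n\bigl(G(W\oplus-)\bigr)\simeq S^{nW}\wedge\Theta_nG$, naturally in $W\in\calJ$.

\item\label{O4} Put $G^{(1)}(V)=\fib(G(V)\to G(V\oplus\R))$. The operation $\sS G(V)=S^V\wedge G(V)$ has a right adjoint given by $\sR G(V)=\Omega^VG^{(1)}(V)$. Its iterates give Weiss' higher derivatives: $\sR^nG(V)=\Omega^{nV}G^{(n)}(V)$. Consequently $\Theta_{n-1}\sR G\simeq\Theta_nG$ as $O(n-1)$-spectra for $n\geq 2$. For $n\geq 1$ one has
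\[
(D_nG)^{(1)}(V)\simeq\Omega^\infty(S^{nV}\wedge\Theta_nG)_{hO(n-1)} .
\]
A spectrum-valued $G$ is polynomial of degree $\leq n$ if and only if $\sR^{n+1}G\simeq 0$. On polynomial functors of degree $\leq n$, the top derivative $\Theta_n$ preserves all limits.
\end{enumerate}

By~\ref{O1} and~\ref{O2}, the spectrum-valued polynomial functors of degree $\leq n$ are generated under colimits by the functors $S^{iV}\wedge E$, with $i\leq n$ and $E$ a spectrum. Hence degrees add under smash products, and they are multiplied by at most $\dim W$ under precomposition with $V\mapsto V\otimes W$. Also, $\sS$ takes homogeneous functors of degree $n$ to homogeneous functors of degree $n+1$.

We need two further facts. For $G\colon\calJ\to\Sp$, let $\calD G$ be the limit of $G$ over the full subcategory of spaces of dimension at least $4$.

\begin{lmm}\label{l:descent}
If $G(U)\to\lim_jT_jG(U)$ is an equivalence for $u\geq 4$, then $\calD G\simeq\lim_jT_jG(0)$, compatibly with the maps from $G(0)$.
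\end{lmm}

\begin{proof}
Since $\calD$ preserves limits, it is enough to show that $G(0)\simeq\calD G$ when $G$ is polynomial. Let $N$ be the functor with value $\bS$ in dimensions less than $4$ and value $0$ otherwise. The fiber of $G(0)\to\calD G$ is the spectrum of natural maps $N\to G$. It vanishes by~\ref{O1}, because $T_nN\simeq 0$ for all $n$.
\end{proof}

\begin{lmm}\label{l:desusp}
Let $G\colon\calJ\to\Sp$ and $n\geq 0$. If $\sS G$ is polynomial of degree $\leq n+1$, then $G$ is polynomial of degree $\leq n$.
\end{lmm}

The proof is given in Appendix~\ref{s:app}.

\subsection{Operads and the delooping map}\label{ss:op}

We regard $E_V$ as a reduced $\infty$-operad. One model is the Fulton--MacPherson operad $\calF_V$. For $k\geq 2$, its component $\calF_V(k)$ is a compact manifold with corners with a free $\Sigma_k$-action. The interior is the configuration space $\Conf_k(V)$ modulo translations and rescalings.

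We use additivity in the following form~\cite[Theorem~5.1.2.2]{Lu}, \cite{BW1,BW2}. The assignment $V\mapsto E_V$ is a symmetric monoidal functor from Euclidean spaces and injective continuous maps, with the cartesian product, to unital operads, with the Boardman--Vogt tensor product. In terms of configuration categories, the functoriality is the evident one and the monoidal structure comes from the cartesian product of configurations. The tensor product is compatible with truncation at arity $k$.\footnote{Truncation is the localization onto the unital operads $P$ for which the cubes obtained by forgetting inputs are cartesian in dimensions greater than $k$. Operation spaces of the internal hom $\mathrm{Alg}_Q(P)$ are limits of operation spaces of $P$ in which every input is replaced by a block of inputs. So $\mathrm{Alg}_Q(P)$ is local whenever $P$ is.} This is the structure that makes~\eqref{eq:BtBa} a natural transformation.

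\begin{notat}
Let $F(V,U)=\Map(E_V,E_{V\oplus U})$, pointed by the inclusion, and let $F_k(V,U)$ be the mapping space of the $k$-truncations. Thus $F=\lim_kF_k$ and $F_1\simeq *$. These are functors on $\calJ\times\calJ$. They are functorial in $U$ by postcomposition, and an inclusion $V\subset V\oplus W$ acts by $f\mapsto f\otimes E_W$. A superscript $V$ or $U$ on $T_n$, $D_n$, or $\Theta_n$ indicates the variable. The operations $\sS$ and $\sR$ always refer to $V$.
\end{notat}

The inclusion $E_V\to E_V\otimes E_W$ is obtained by tensoring with the unit $E_0\to E_W$. Therefore, coherently in all variables,
\begin{equation}\label{eq:restrict}
\text{the restriction of $f\otimes E_W$ to $E_V$ is the composite }E_V\xrightarrow{f}E_{V\oplus U}\to E_{V\oplus W\oplus U}.
\end{equation}
Since $\Aut(E_V)$ is a union of components of $F(V,0)$, one has $\Theta_g\Ba\simeq\Sigma\Theta_gF(-,0)$ for $g\geq1$.

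\begin{const}\label{c:scan}
Let $\calE(V,U)$ be the space of smooth embeddings $V\to V\oplus U$. It is naturally equivalent to $O(V\oplus U)/O(U)$. Put
\[
F^{sm}(V,U)=\fib\bigl(\calE(V,U)\to F(V,U)\bigr).
\]
Let $B(V,U)\subset\calE(V,U)$ consist of the embeddings at bounded distance from the inclusion. For such an $f$, the rescalings $x\mapsto tf(x/t)$, $0<t\leq 1$, converge to the inclusion as $t\to 0$, through injective maps. This path defines a natural transformation $B\to F^{sm}$.

Let $\Emb_c(V,U)\subset B(V,U)$ consist of the embeddings that are standard outside a compact set. Conjugation by the translations of $V$ gives a map $\Emb_c(V,U)\to\Omega^VB(V,U)$, which we call \emph{scanning}.
\end{const}

\begin{thm}[\cite{BW1}; see also~\cite{DT}]\label{th:deloop}
For $u\geq3$, the composite $\Emb_c(V,U)\to\Omega^VB(V,U)\to\Omega^VF^{sm}(V,U)$ is a weak equivalence.
\end{thm}

For $U=0$ the elements of $B(V,0)$ are diffeomorphisms, and the rescaling path lies in $\Topo(V)$. So $B(V,0)\to F^{sm}(V,0)$ factors through $F^{top}(V)=\fib(\Diff(V)\to\Topo(V))$. Morlet's theorem says that $\Emb_c(V,0)\to\Omega^VF^{top}(V)$ is an equivalence for $v\geq5$, see~\cite{KS}.

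\subsection{Algebraic $K$-theory and topological cyclic homology}\label{ss:K}

For a space $X$, let $A(X)\to\TC(X)$ be the integral cyclotomic trace, and let $LX$ be the free loop space. Denote by $\Wh(X)$ and $\Wh^{\TC}(X)$ the cofibers of the unit maps from $\Sigma^\infty_+X$ to $A(X)$ and to $\TC(X)$. For a point, the maps to $\mathrm{THH}(\bS)=\bS$ split the units. They identify the cyclotomic trace with
\begin{equation}\label{eq:split}
\mathrm{id}\vee\mathrm{trc}\colon\ \bS\vee\Wh(*)\longrightarrow\bS\vee\Wh^{\TC}(*).
\end{equation}
We use the following results.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} The functors $A$, $\Wh$, and $\Sigma^\infty_+L$ are $1$-analytic, and the first Goodwillie derivative of $\Wh$ at a point is trivial~\cite{G1,G2}.

\item\label{K2} For a $2$-connected map $X\to Y$, the trace induces an equivalence from the cofiber of $A(X)\to A(Y)$ to the cofiber of $\TC(X)\to\TC(Y)$~\cite{DGM}.

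\item\label{K3} Put $\Lambda=\Sigma^\infty_+LX$. Naturally in $X$, the spectrum $\TC(X)$ is the pullback of
\[
\textstyle\prod_p\TC(X)^\wedge_p\longrightarrow\prod_p(\Lambda^\wedge_p)^{hS^1}\longleftarrow\Lambda^{hS^1},
\]
and $\TC(X)^\wedge_p$ is the $p$-completion of a pullback $\Sigma\Lambda_{hS^1}\times_\Lambda\Lambda$. The transfers give a $p$-adic equivalence $\Sigma\Lambda_{hS^1}\to\lim_r\Lambda_{hC_{p^r}}$. See~\cite{BHM,DGM} and~\cite[Theorem~IV.3.6]{NS}.
\end{enumerate}

Let $\Phi$ be a $1$-analytic functor from spaces to spectra. The $i$-th layer of its Goodwillie tower at a point, evaluated on $S(U)$, has the form $(E\wedge S^{iU})_{h\Sigma_i}$ for a $\Sigma_i$-spectrum $E$~\cite{G3}. This is homogeneous of degree $i$ in $U$. By~\ref{O1}, the Taylor tower of $U\mapsto\Phi(S(U))$ is therefore the Goodwillie tower evaluated on $S(U)$. For $u\geq4$, the connectivity of the map to its $j$-th stage tends to infinity with $j$.

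\section{The Taylor tower in the normal direction}\label{s:tower}

In the first subsection we study total fibers of cubes of configuration spaces. In the second we recover $F(V,0)$ from the Taylor tower of $F(V,-)$. In the third we show that the layers of this tower are polynomial in $V$.

\subsection{Cubes of configuration spaces}

\begin{const}\label{c:z}
Fix $k\geq2$ and $w\geq1$, and write $\underline k=\{1,\ldots,k\}$. Let $\calQ=\{\calQ_S\}$ be a cube of functors from $\calJ$ to unpointed spaces, contravariant in $S\subset\underline k$, such that $\colim_\calJ\calQ_{\underline k}$ is contractible. For $x\in\calQ_{\underline k}(Y)$, let $Z_x(U)$ be the total fiber of $\calQ(Y\oplus U)$ at $x$.

By~\ref{O3}, the spectra $S^{-wY}\wedge\Theta_wZ_x$ form a local system on the category of pairs $(Y,x)$. The classifying space of this category is $\colim_\calJ\calQ_{\underline k}$, so the local system is constant. Thus there is a spectrum $z(\calQ)$, functorial in $\calQ$, with
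\begin{equation}\label{eq:z}
\Theta_wZ_x\simeq S^{wY}\wedge z(\calQ)\quad\text{naturally in }(Y,x).
\end{equation}
For $\calQ_S=\Conf_S$ we denote this spectrum by $z_{k,w}$. It carries an action of $\Sigma_k$.
\end{const}

\begin{lmm}\label{l:z}
For the cube of configuration spaces the following hold.
\begin{enumerate}[label=(\roman*)]
\item If $y=\dim Y\geq3$, then $Z_x(0)$ is $((k-1)(y-2)+1)$-connective, and $Z_x(0)\simeq\lim_jT_jZ_x(0)$.
\item The spectrum $z_{k,w}$ is $(1-2w)$-connective, and it is trivial if $w<k-1$.
\item As a $\Sigma_k$-spectrum, $z_{k,w}$ lies in the thick subcategory generated by $(\Sigma_k)_+\wedge z_{k,w}$.
\end{enumerate}
\end{lmm}

\begin{proof}
Take fibers along the maps that forget the last point. This identifies $Z_x(U)$ with the total fiber of the $(k-1)$-cube $S\mapsto(Y\oplus U)\setminus\{x_i\}_{i\in S}$, based at $x_k$. Each vertex is the join of $Y\setminus\{x_i\}_{i\in S}$ with $S(U)$. So for $y\geq3$ the cube is equivalent, naturally in $U$, to $S\mapsto\bigvee_SS^U\wedge S^{y-1}$ with the collapse maps. Hence $Z_x(U)$ is the $(k-1)$-st cross effect of the identity functor, with all arguments equal to $S^U\wedge S^{y-1}$.

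The Goodwillie tower of the identity converges on simply connected spaces, and its $w$-th derivative $\partial_w$ is a wedge of copies of $S^{1-w}$~\cite{G3}. It induces a convergent tower for $Z_x(U)$ with layers
\[
\Omega^\infty\bigl(\partial_w\wedge\mathrm{Surj}(\underline w,\underline{k-1})_+\wedge(S^U\wedge S^{y-1})^{\wedge w}\bigr)_{h\Sigma_w}.
\]
This is a tower of principal fibrations whose $w$-th layer is homogeneous of degree $w$ in $U$. By~\ref{O1} it is the Taylor tower of $Z_x$. Statements (i) and (ii) follow.

For (iii), let $\Gamma\subset\Sigma_k$ be a non-trivial subgroup. Let $W$ be the orthogonal complement of the $\Gamma$-fixed vectors in $\R^k$, and let $q_i\in W$ be the projection of the $i$-th basis vector. The map $i\mapsto q_i$ is $\Gamma$-equivariant and not constant. Consider the inclusion of cubes $\Conf_S(Y)\to\Conf_S(Y\oplus W)$, where $\Gamma$ acts on the labels and on $W$. It induces the Euler class
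\begin{equation}\label{eq:eulerz}
z_{k,w}\longrightarrow S^{wW}\wedge z_{k,w}.
\end{equation}
The maps $(x_i)\mapsto(x_i,tq_i)$, $0\leq t\leq1$, form an equivariant homotopy of maps of cubes. At $t=1$ the map factors through the cube $S\mapsto\prod_b\Conf_{S\cap b}(Y)$, where $b$ runs over the non-empty fibers of $i\mapsto q_i$. There are at least two such fibers, so every factor of this cube is constant in some direction. Its total fibers are therefore contractible, and~\eqref{eq:eulerz} is $\Gamma$-equivariantly null.

It follows that $z_{k,w}$ is a $\Gamma$-equivariant retract of $S(wW)_+\wedge z_{k,w}$. The sphere $S(wW)$ is a finite $\Gamma$-complex whose isotropy groups are proper subgroups. By induction on the order of $\Gamma$, the $\Gamma$-spectrum $z_{k,w}$ lies in the thick subcategory generated by $\Gamma_+\wedge z_{k,w}$.
\end{proof}

The last step is a standard induction with Euler classes, compare~\cite{MNN}.

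\subsection{Convergence in codimension zero}

Let $L_k=\fib(F_k\to F_{k-1})$. The operad $\calF_V$ is built by attaching the cell $(\calF_V(k),\partial\calF_V(k))$ in each arity $k\geq2$. This gives the usual description of the fibers of the arity tower~\cite{GW}; the analogue for bimodules is used in~\cite[Section~7.1]{DT}. An extension of a $(k-1)$-truncated map is an equivariant lift of $\calF_V(k)$ along the matching map
\[
E_{V\oplus U}(k)\longrightarrow\lim_{S\subsetneq\underline k}E_{V\oplus U}(S),
\]
prescribed on the boundary. In particular,
\begin{equation}\label{eq:Lk}
L_k(V,U)\simeq\bigl\{\text{$\Sigma_k$-equivariant sections of $x\mapsto Z_x(U)$ over $\calF_V(k)$, trivial on $\partial\calF_V(k)$}\bigr\}.
\end{equation}
This description is natural for inclusions of source operads and of target operads.

\begin{notat}
For $j\geq0$ and $g,w\geq1$ put
\[
X_j(V)=T_j^UF(V,0),\qquad\theta_w(V)=\Theta^U_wF(V,-),\qquad A_g(U)=\Theta^V_gF(-,U),\qquad A_{g,j}=T_jA_g(0).
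\]
The functor $T_j$ is built from finite limits and a sequential colimit, so $A_{g,j}\simeq\Theta_gX_j$ by~\ref{O2}.
\end{notat}

\begin{pro}\label{p:conv}
One has $T_j^UF\simeq T_j^UF_k$ for $k\geq j+1$. In particular $X_0\simeq*$. For $v\geq3$ the map $\Omega F(V,0)\to\lim_j\Omega X_j(V)$ is an equivalence.
\end{pro}

\begin{proof}
The manifold $\calF_V(k)$ has dimension $(k-1)v-1$. By Lemma~\ref{l:z}(i) and obstruction theory, all fibers of $F_k\to F_{k-1}$ are $((k-1)(u-2)+2)$-connective when $u\geq3$. Hence $F\to F_k$ is $(k(u-2)+2)$-connected, and the first claim follows from~\ref{O1}.

The section space~\eqref{eq:Lk} is a finite limit of the functors $Z_x$. So for $v\geq3$, Lemma~\ref{l:z}(i) shows that the Taylor tower of $L_k(V,-)$ converges at $U=0$. By induction the same holds for $\Omega F_k$, which is the fiber of $\Omega F_{k-1}\to L_k$. Now pass to the limit over $k$ and exchange the two limits.
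\end{proof}

\subsection{Polynomiality in the source}

\begin{thm}\label{th:poly}
The functor $\theta_w\colon\calJ\to\Sp$ is polynomial of degree $\leq w$. For $g\geq1$ the spectrum $\Theta_g\theta_w$ is $(2-2w-g)$-connective.
\end{thm}

The difficulty is that~\eqref{eq:Lk} is contravariant in $\calF_V(k)$, so it does not display the functoriality in $V$. We get around this by duality. The only property of the tensor product that we need is~\eqref{eq:restrict}.

\begin{proof}
By Proposition~\ref{p:conv}, $\theta_w$ is a finite extension of the functors $\theta=\Theta_w^UL_k$ with $2\leq k\leq w+1$. It is enough to prove both statements for each of them. Write $z=z_{k,w}$. The $O(w)$-action plays no role in this proof.

\smallskip\noindent\textbf{Step 1: duality.} Let $K(V)=\calF_V(k)/\partial\calF_V(k)$. Since $\Theta_w$ preserves finite limits, \eqref{eq:z} and~\eqref{eq:Lk} give
\[
\theta(V)\simeq\Map\bigl(K(V),S^{wV}\wedge z\bigr)^{h\Sigma_k}.
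\]
By~\eqref{eq:restrict}, the equivariant evaluation map $K(V)\wedge\theta(V)\to S^{wV}\wedge z$ is natural in $V$.

Let $\overline V=V^k/V$. Its open subset $\Conf_k(V)/V$ has one-point compactification $\Sigma K(V)$, where the suspension coordinate is the scale. The collapse map followed by the diagonal is a map
\[
S^{\overline V}\longrightarrow\Sigma K(V)\longrightarrow\Sigma K(V)\wedge\calF_V(k)_+ .
\]
It is $\Sigma_k$-equivariant and natural in $V$. By Atiyah duality it identifies the dual of $K(V)$ with $S^{-\overline V}\wedge\Sigma\calF_V(k)_+$. Combining it with evaluation, we obtain an equivariant natural transformation
\begin{equation}\label{eq:PD}
S^{\overline V}\wedge\theta(V)\longrightarrow\Sigma\calF_V(k)_+\wedge S^{wV}\wedge z.
\end{equation}
For each $V$, its adjoint $\theta(V)\to\bigl(S^{-\overline V}\wedge\Sigma\calF_V(k)_+\wedge S^{wV}\wedge z\bigr)^{h\Sigma_k}$ is an equivalence.

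\smallskip\noindent\textbf{Step 2: inverting $\sS$.} The expression $S^{-\overline V}$ is not a functor on $\calJ$. We therefore pass to the Spanier--Whitehead category
\[
\calC=\colim\bigl(\Fun(\calJ,\Sp)\xrightarrow{\sS}\Fun(\calJ,\Sp)\xrightarrow{\sS}\cdots\bigr),
\]
a plain filtered colimit of $\infty$-categories. It is stable and idempotent complete. The cyclic permutation of $S^{3V}$ is naturally homotopic to the identity, since $SO(3)$ is connected. So $\calC$ is the symmetric monoidal category obtained by inverting the object $V\mapsto S^V$~\cite[Section~2]{Ro}. Evaluation at each $V$ extends to an exact symmetric monoidal functor $\calC\to\Sp$, and together these functors detect equivalences.

The object $S^{\overline V}$ is invertible in $\calC$. Thus~\eqref{eq:PD} becomes an equivariant map $\theta\to\mathcal Y\wedge z$, where
\[
\mathcal Y=S^{-\overline V}\wedge\Sigma\calF_V(k)_+\wedge S^{wV}.
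\]
For any $\Sigma_k$-object $\mathcal Y'$ of $\calC$, the fixed points $(\mathcal Y'\wedge z)^{h\Sigma_k}$ have the following properties. They exist, agree with the homotopy orbits, are preserved by exact functors, and lie in the thick subcategory generated by the underlying object of $\mathcal Y'\wedge z$. Indeed, these properties hold with $(\Sigma_k)_+\wedge z$ in place of $z$, and they pass to cofibers and retracts, so Lemma~\ref{l:z}(iii) applies. By Step~1, the induced map $\theta\to(\mathcal Y\wedge z)^{h\Sigma_k}$ is an equivalence in $\calC$.

\smallskip\noindent\textbf{Step 3: the layers.} The functor $\Sigma^\infty_+\calF_V(k)\simeq\Sigma^\infty_+\Conf_k(V)$ is polynomial of degree $k-1$. For $0\leq i\leq k-1$, the value of its $i$-th layer is a wedge of spheres of dimension $i(v-1)$~\cite{ALV}. By Step~2, this gives a finite filtration of $\theta$ in $\calC$, which we lift to a finite stage of the colimit.

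Thus, for large $N$, the functor $\sS^N\theta$ has a finite filtration whose $i$-th quotient is homogeneous of degree $N+g$, where $g=w-(k-1)+i$. Here we use that the homogeneous functors of a given degree form a thick subcategory. Note that $i\leq g\leq w$. The value of the $i$-th quotient at $V$ is a homotopy orbit spectrum, and by Lemma~\ref{l:z}(ii) its connectivity is at least
\[
Nv-(k-1)v+1+i(v-1)+wv+(1-2w)=(N+g)v+2-2w-i .
\]

In particular $\sS^N\theta$ is polynomial of degree $\leq N+w$. By Lemma~\ref{l:desusp}, $\theta$ is polynomial of degree $\leq w$. It follows that $\sS^ND_g\theta\simeq D_{N+g}\sS^N\theta$, so
\[
D_g\theta(V)=(S^{gV}\wedge\Theta_g\theta)_{hO(g)}\quad\text{is $(gv+2-2w-g)$-connective for all $V$.}
\]
The spectrum $\Theta_g\theta\simeq\sR^gD_g\theta(0)$ is a finite limit of shifts of such values, so it is bounded below. Suppose that its lowest non-zero homotopy group $\pi$ lies in a degree less than $2-2w-g$. Let $\tau$ be the generator of $\pi_0O(g)$. Taking $v=0$ and $v=1$ shows that $1-\tau$ and $1+\tau$ are both surjective on $\pi$. Their composite is zero, so $\pi=0$, a contradiction.
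\end{proof}

\begin{cor}\label{c:poly}
The functor $\Omega X_j$ is polynomial of degree $\leq j$, and $A_{g,j}$ is $(2-2j-g)$-connective.
\end{cor}

\begin{proof}
The fiber of $X_j\to X_{j-1}$ is $\Omega^\infty((\theta_j)_{hO(j)})$. It is polynomial of degree $\leq j$ and has derivatives $(\Theta_g\theta_j)_{hO(j)}$. Also $\Omega X_j$ is the fiber of a map from $\Omega X_{j-1}$ to this functor. Both claims follow by induction on $j$.
\end{proof}

\section{Concordances}\label{s:conc}

The bound in Corollary~\ref{c:poly} gets worse as $j$ grows, so it says nothing about the limit. In this section we use the delooping to bring in concordance theory, which controls the limit. We first set up a strictly functorial stabilization, then compare it with the tensor product of operads, and finally study concordances of the complement.

\subsection{Polar stabilization}

Let $H=[0,\infty)$. For a manifold $M$ without boundary, let $C(M)$ be the space of compactly supported diffeomorphisms of $M\times H$. If $M$ is the interior of a compact manifold, this is a model for its concordance space. Let $\CE(V,U)$ be the space of neat embeddings $V\times H\to V\times U\times H$ that are standard outside a compact set. An element of either space has the form
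\[
e(x,s)=\bigl(f(x,s),\,\lambda(x,s)\,s\bigr)
\]
with $\lambda$ smooth and positive.

\begin{const}\label{c:polar}
For $W\in\calJ$, define $\sigma_We$ on the product with $W$ by
\begin{equation}\label{eq:polar}
\sigma_We(x,y,s)=\Bigl(f(x,\rho),\ \sqrt{\lambda(x,\rho)}\;y,\ \lambda(x,\rho)\,s\Bigr),\qquad\rho=s+|y|^2,\quad y\in W.
\end{equation}
In the coordinates $(x,\rho,y)$ this is a map of disc bundles covering $e$. So it is again a diffeomorphism, respectively a neat embedding, and it has compact support.

More generally, let $e\in C(M)$, and let $\xi$ be a Euclidean vector bundle over $M$ with a metric connection. Define $\sigma_\xi e\in C(\xi)$ by~\eqref{eq:polar}, where the vector $y\in\xi_x$ in the middle entry is first carried to $\xi_{f(x,\rho)}$. We do this by parallel transport along the path $r\mapsto f(x,r)$, as $r$ decreases from $\infty$ to $\rho$.
\end{const}

If $\xi'$ is a second such bundle over $M$, pulled back to the total space of $\xi$, then
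\begin{equation}\label{eq:assoc}
\sigma_{\xi'}\sigma_\xi e=\sigma_{\xi\oplus\xi'}e.
\end{equation}
Indeed, both sides evaluate $f$ and $\lambda$ at $s+|y|^2+|y'|^2$. The path used to transport $y'$ on the left projects to a reparametrization of the path used on the right.

By~\eqref{eq:assoc}, $V\mapsto C(V)$ is a functor on $\calJ$. The spaces $\CE(V,U)$ form a functor on $\calJ\times\calJ$, by $\sigma$ in the first variable and postcomposition in the second. Put
\[
\Psi(V,U)=C\bigl(V\times(U\setminus0)\bigr).
\]
This is a subfunctor of $C(V\oplus U)$. Restriction to $V\times0\times H$ gives a strictly natural sequence
\begin{equation}\label{eq:isoext}
\Psi(V,U)\longrightarrow C(V\oplus U)\longrightarrow\CE(V,U).
\end{equation}
It is a homotopy fiber sequence by isotopy extension and uniqueness of tubular neighborhoods. The normal derivative does not contribute, since the space of compactly supported maps $V\times H\to GL(U)$ is contractible.

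\subsection{Delooping concordance embeddings}

The polar stabilization is not the product with an identity map, which is the stabilization used for $B$ and $F$. The following functor receives natural maps from both kinds of spaces.

\begin{const}\label{c:Bbar}
Let $\overline B(V,U)$ be the space of neat embeddings $e=(f,\lambda s)\colon V\times H\to V\times U\times H$, with no condition on supports, for which $|f(x,s)-x|$ and $|\sqrt{\lambda s}-\sqrt s|$ are bounded. Formula~\eqref{eq:polar} preserves these conditions and makes $\overline B$ a functor on $\calJ\times\calJ$. The map $B\to\overline B$, $f\mapsto f\times\mathrm{id}_H$, is strictly natural.

This map is a weak equivalence. Indeed, by uniqueness of collars, any compact family in $\overline B$ can be deformed, boundedly and keeping the products fixed, to a family of embeddings that are products near the boundary. Then translate to infinity in the coordinate $t=\sqrt s$, filling in with the product. A homotopy inverse, which is not natural in $V$, is the restriction $\partial$ to the boundary.

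Conjugation by translations of $V$ commutes with $\sigma$. It therefore defines a natural transformation $\sS\,\CE\to\overline B$. Taking the adjoint, we get natural transformations
\begin{equation}\label{eq:compare}
\CE\longrightarrow\sR\overline B\xleftarrow{\ \simeq\ }\sR B\longrightarrow\sR F^{sm}.
\end{equation}
\end{const}

\begin{pro}\label{p:compare}
For $u\geq3$, the composite $\CE(V,U)\to\sR F^{sm}(V,U)$ induces an isomorphism on $\pi_q$ for $q\geq1$. For $v\geq5$, the same holds for $C(V)=\CE(V,0)\to\sR F^{top}(V)$.
\end{pro}

\begin{proof}
The first map of~\eqref{eq:compare} assigns to $e$ and $x\in S^V$ a point of $\overline B^{(1)}(V,U)$. This point consists of the translate of $e$ by $x$ and the path of translates of $\sigma_\R e$ by $(x,a)$, $a\in[0,\infty]$. Compare the two fiber sequences
\begin{gather*}
\Emb_c(V\oplus\R,U)\longrightarrow\CE(V,U)\xrightarrow{\ \partial\ }\Emb_c(V,U),\\
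\Omega^{V\oplus\R}B(V\oplus\R,U)\longrightarrow\sR\overline B(V,U)\longrightarrow\Omega^VB(V,U).
\end{gather*}
In the first, the fiber is identified with the embeddings supported in $t=\sqrt s>0$. In the second we use $\partial$ to identify $\overline B$ with $B$. The map of bases is scanning.

Let $e$ be supported in $t>0$. Translating it to $t=\infty$ gives a path to the base point in the contractible fiber of $\partial\colon\overline B\to B$. The embedding $\partial\sigma_\R e$ consists of $e$ in the half-space $t>0$ and its mirror image in $t<0$. So the loop in $B(V\oplus\R,U)$ assigned to $e$ has two parts. First $e$ and its mirror image come in from $+\infty$ and $-\infty$, respectively. Then both are translated to $-\infty$. Pushing the mirror image off to $-\infty$ deforms this to the loop of translates of $e$ alone. The deformation commutes with translations of $V$. Hence the map of fibers is also scanning, up to the direction of the last loop coordinate.

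The first statement now follows from Theorem~\ref{th:deloop} and the five lemma. The second follows in the same way from Morlet's theorem.
\end{proof}

For the first derivative we need a version for spectra. For an open subset $O\subset U$ and $r\geq0$, let $C_r(V\times O)$ be the space of bounded diffeomorphisms of $\R^r\times V\times O\times H$ supported in the product of $\R^r$ with a compact set. Stabilization followed by scanning gives maps
\[
C_r(V\times O)\longrightarrow C_r(\R\times V\times O)\longrightarrow\Omega C_{r+1}(V\times O).
\]
The spaces $\colim_VC_r(V\times O)$ form the \emph{concordance spectrum} $\bC(O)$.

\begin{thm}[Stable parametrized $h$-cobordism theorem \cite{WJR,WW,Pi}]\label{th:WJR}
The spectrum $\bC(O)$ is an $\Omega$-spectrum. With the functoriality given by stabilization and extension by the identity, it is a functor of the homotopy type of $O$, naturally equivalent to $\Sigma^{-2}\Wh(O)$.
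\end{thm}

In general one has to use the non-connective Whitehead spectrum here. For $O=U$ and $O=U\setminus0$ this makes no difference. Put
\[
\bW(U)=\cofib\bigl(\Wh(S(U))\to\Wh(*)\bigr),\qquad\text{so that }\bW(0)=\Wh(*).
\]

\begin{pro}\label{p:first}
There is a natural transformation $\bW(U)\to\Sigma^2\Theta_1^VF^{sm}(-,U)$ that induces an equivalence on $T_j$ for every $j$. At $U=0$ it factors through an equivalence $\Wh(*)\simeq\Sigma^2\Theta_1F^{top}=\cofib(\bS\to\Theta_1\Bt)$.
\end{pro}

\begin{proof}
The $r$-th space of the $\Omega$-spectrum $\Theta_1G$ is $\colim_V\Omega^VG^{(1)}(\R^r\oplus V)$. Restriction to $\R^r\times V\times 0\times H$ and translation in $V$ give maps
\[
C_r(V\times U)\longrightarrow\Omega^V\overline B^{(1)}(\R^r\oplus V,U),
\]
as in Construction~\ref{c:Bbar}. They are natural in $V$ and $U$, and trivial on $C_r(V\times(U\setminus0))$. They commute with the structure maps in $r$, which are also defined by translation. We obtain a natural map
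\[
\Sigma^{-2}\bW(U)\simeq\cofib\bigl(\bC(U\setminus0)\to\bC(U)\bigr)\longrightarrow\Theta^V_1F^{sm}(-,U).
\]
For $u\geq3$ it is an isomorphism on $\pi_q$ for $q\geq2$, by~\eqref{eq:isoext} and Proposition~\ref{p:compare}. So its fiber is bounded above, uniformly in $u\geq 3$, and all derivatives of the fiber vanish. Both sides have trivial $T_0$, since $S(U)$, $\calE(V,U)$, and $F(V,U)$ become highly connected as $u$ grows. Hence the Taylor tower of the fiber is trivial.

At $U=0$ the construction factors through $\bC(*)\to\Theta_1F^{top}$. This is an isomorphism on $\pi_q$ for $q\geq1$ by Proposition~\ref{p:compare}. For $q\leq0$ both groups vanish. Indeed, $\Wh(*)$ is $3$-connective, and $\Topo(n)/O(n)\to\Topo(n+1)/O(n+1)$ is $(n+2)$-connected for large $n$~\cite{KS}.
\end{proof}

\subsection{Concordances of the complement}

For $h\geq1$ consider the functor $\psi_h(U)=\Theta^V_h\Psi(-,U)$, with values in $O(h)$-spectra. It vanishes at $U=0$. The next theorem says that its Taylor tower at $U=0$ vanishes as a pro-object.

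\begin{thm}\label{th:null}
For $h\geq1$ and $j\geq0$, the map $T_{2j}\psi_h(0)\to T_j\psi_h(0)$ is null as a map of spectra, and the map $T_{(h+1)j}\psi_h(0)\to T_j\psi_h(0)$ is null as a map of $O(h)$-spectra.
\end{thm}

The theorem follows from a geometric lemma. Over $U\setminus0$, the radial direction splits a trivial summand $W$ off the trivial bundle $U\otimes W$. So stabilization in the normal direction $U\otimes W$ should factor through stabilization in the source direction $W$. For $W\in\calJ$ write $c_W(U)=U\oplus(U\otimes W)$.

\begin{lmm}\label{l:absorb}
The map $\Psi(V,U)\to\Psi(V,c_WU)$ factors up to homotopy through $\Psi(V,U)\to\Psi(V\oplus W,U)$. The factorization holds in the category of pointed functors of $(V,U)$ with an action of $O(W)$.
\end{lmm}

\begin{proof}[Proof of Theorem~\ref{th:null}]
Apply $\Theta_h^V$ to Lemma~\ref{l:absorb}. By~\ref{O3}, the map $\psi_h\to\psi_h\circ c_W$ factors $O(h)\times O(W)$-equivariantly through the Euler class $\psi_h\to S^{\R^h\otimes W}\wedge\psi_h$. For $W=\R$ the Euler class is null after forgetting the actions. For $W=\R^h$ it is null for the diagonal action of $O(h)$, because $\R^h\otimes\R^h$ has a non-zero invariant vector.

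In either case the composite $\psi_h\to T_j\psi_h\to(T_j\psi_h)\circ c_W$ is null in the same sense. Its target is polynomial of degree $\leq j'=(1+\dim W)j$. By the universal property~\ref{O1}, the composite
\[
T_{j'}\psi_h\longrightarrow T_j\psi_h\longrightarrow(T_j\psi_h)\circ c_W
\]
is null as well. Now evaluate at $U=0$. Since $c_W(0)=0$, the second map becomes the identity and $O(W)$ acts trivially.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:absorb}]
The radial field is not preserved when $U$ is enlarged, so we add a choice of outward field to the data. For a smooth map $b\colon U\to U$ with $\langle b(y),y\rangle\geq0$ for all $y$, put
\[
O_b=\{y\in U:\langle b(y),y\rangle>0\}\subset U\setminus0.
\]
Let $\widetilde\Psi(V,U)$ be the space of pairs $(e,b)$ with $e\in C(V\times O_b)$. For a family, we require the total support to be compact and to lie in the open set where $\langle b(y),y\rangle>0$. The base point is $(\mathrm{id},0)$.

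An inclusion $U\subset U\oplus U'$ sends $(e,b)$ to $(\sigma_{U'}e,b')$, where $b'(y,y')=(b(y),0)$. Note that $O_{b'}=O_b\times U'$. With $\sigma$ in the first variable, this makes $\widetilde\Psi$ a functor on $\calJ\times\calJ$. The forgetful map $\widetilde\Psi\to\Psi$ is natural. It is an equivalence, since the linear homotopy from $b$ to $\mathrm{id}_U$ only enlarges $O_b$.

On $O_b$ let $\nu=b/|b|$. The trivial bundle $U\otimes W$ splits orthogonally as
\[
U\otimes W=(\nu\otimes W)\oplus(\nu^\perp\otimes W),
\]
and we identify the first summand with the trivial bundle $W$. Give $\nu^\perp$ the connection obtained by projecting the trivial one. Define
\[
\alpha\colon\widetilde\Psi(V\oplus W,U)\longrightarrow\Psi(V,c_WU),\qquad\alpha(e,b)=\sigma_{\nu^\perp\otimes W}\,e\ \in\ C\bigl(V\times O_b\times(U\otimes W)\bigr).
\]
This map is $O(W)$-equivariant, and it is natural in $V$ by~\eqref{eq:assoc}. Under $U\subset U\oplus U'$, the bundle $\nu^\perp$ is replaced by the sum of its pullback and the trivial bundle $U'$, with the sum connection. So $\alpha$ is natural in $U$, again by~\eqref{eq:assoc}.

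Let $\nabla^0$ be the sum connection on $W\oplus(\nu^\perp\otimes W)$, let $\nabla^1$ be the trivial connection on $U\otimes W$, and put $\nabla^t=(1-t)\nabla^0+t\nabla^1$. The maps
\[
\widetilde\Psi(V,U)\longrightarrow\Psi(V,c_WU),\qquad(e,b)\longmapsto\sigma_{(U\otimes W,\nabla^t)}\,e,
\]
are natural and equivariant for the same reasons. For $t=0$ we get $\alpha(\sigma_We,b)$ by~\eqref{eq:assoc}. For $t=1$ we get the image of $e$ under the map induced by $U\subset c_WU$. This is the required homotopy.
\end{proof}

\section{Topological cyclic homology of the unit spheres}\label{s:TC}

Theorem~\ref{th:null} has no analogue for the first derivative of $F$, where $h=0$ and there is no Euler class. In this section we compute the corresponding limit with the cyclotomic trace.

\begin{thm}\label{th:TC}
There is an equivalence $\lim_jT_j\bW(0)\simeq\Wh^{\TC}(*)$, under which the map from $\bW(0)=\Wh(*)$ is the cyclotomic trace.
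\end{thm}

Put $\Lambda(U)=\Sigma^\infty_+LS(U)$, and recall the limit $\calD$ from Subsection~\ref{ss:oc}.

\begin{lmm}\label{l:loops}
For every $m\geq1$ one has $\calD(\Lambda_{hC_m})\simeq0$.
\end{lmm}

\begin{proof}
Evaluating a loop at the $m$-th roots of unity gives a $C_m$-equivariant map $LS(U)\to S(U)^m$. Hence $\Lambda\to T_j\Lambda$ factors equivariantly as
\[
\Lambda\longrightarrow S(U)^m_+\wedge\Lambda\longrightarrow S(U)^m_+\wedge T_j\Lambda\longrightarrow T_j\Lambda .
\]
The functor $\Sigma^\infty_+S(U)=\fib(\bS\to\Sigma^\infty S^U)$ is polynomial of degree one. So the third term is polynomial of degree $\leq j+m$, and $T_{j+m}\Lambda\to T_j\Lambda$ factors equivariantly through it. This term vanishes at $U=0$, because $S(0)$ is empty. Since $T_j$ commutes with homotopy orbits, the tower $T_j(\Lambda_{hC_m})(0)$ has trivial limit.

For $u\geq4$ the connectivity of $\Lambda(U)\to T_j\Lambda(U)$ tends to infinity, by~\ref{K1}. The same is then true for the homotopy orbits, and we conclude by Lemma~\ref{l:descent}.
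\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:TC}]
The functor $\calD$ preserves limits and hence $p$-completions. By~\ref{K3}, the functor $U\mapsto\TC(S(U))$ is obtained by these operations from $\Lambda$ and the functors $\Lambda_{hC_{p^r}}$. So Lemma~\ref{l:loops} gives $\calD\,\TC(S(-))\simeq0$. Also $\calD\,\Sigma^\infty_+S(-)\simeq0$ by Lemma~\ref{l:descent}. Therefore $\calD\,\Wh^{\TC}(S(-))\simeq0$.

Define $\bW^{\TC}$ in the same way as $\bW$, using $\Wh^{\TC}$. The trace gives a commutative square
\[
\begin{array}{ccc}
\Wh(*)=\bW(0)&\longrightarrow&\calD\bW\\
\downarrow&&\downarrow\\
\Wh^{\TC}(*)=\bW^{\TC}(0)&\longrightarrow&\calD\bW^{\TC}.
\end{array}
\]
We have just shown that the lower map is an equivalence. The right map is an equivalence by~\ref{K2}, since $S(U)$ is simply connected for $u\geq4$. Finally, $\calD\bW\simeq\lim_jT_j\bW(0)$ by~\ref{K1} and Lemma~\ref{l:descent}.
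\end{proof}

\section{Proof of Main Theorems~\ref{th:main1} and~\ref{th:main2}}\label{s:proof}

In the first subsection we show that for $g\geq 2$ the tower $A_{g,j}$ is essentially constant in $j$. In the second we deduce that the derivatives in $V$ commute with the limit over $j$. The theorems are proved in the third.

\subsection{The towers of higher derivatives}

The fiber sequence $\calE(V,U)\to BO(U)\to BO(V\oplus U)$ and~\ref{O3} give
\begin{equation}\label{eq:stiefel}
\Theta_g^V\calE(-,U)\simeq\Sigma^{-1}S^{gU}\wedge\Theta_gBO,\qquad g\geq1.
\end{equation}
This functor of $U$ is polynomial of degree $\leq g$.

\begin{pro}\label{p:P}
Let $g\geq2$.
\begin{enumerate}[label=(\roman*)]
\item For every $n$, the spectrum $\lim_j\,(S^{g\R^n}\wedge A_{g,j})_{hO(g-1)}$ is $(g(n-5)+2)$-connective.
\item The spectrum $\lim_jA_{g,j}$ is $(2-5g)$-connective, and the map $\Theta_g\Topo\to\lim_jA_{g,j}$ is an equivalence.
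\end{enumerate}
\end{pro}

\begin{proof}
Put $h=g-1$. The definition of $F^{sm}$ and the sequence~\eqref{eq:isoext} give two fiber sequences of functors from $\calJ$ to $O(h)$-spectra:
\begin{gather}
\Theta_g^VF^{sm}(-,U)\longrightarrow\Theta_g^V\calE(-,U)\longrightarrow A_g(U),\label{eq:seq1}\\
\psi_h(U)\longrightarrow S^{hU}\wedge\Theta_hC\longrightarrow\Theta^V_h\CE(-,U).\label{eq:seq2}
\end{gather}
By Proposition~\ref{p:compare} and~\ref{O4}, the last term of~\eqref{eq:seq2} maps to the first term of~\eqref{eq:seq1} by an equivalence for $u\geq3$. So their Taylor towers agree. The two connecting maps then compose to a map of towers of $O(h)$-spectra
\[
A_{g,j}\longrightarrow\Sigma^2T_j\psi_h(0).
\]
Its fiber is an extension of $T_j\Theta^V_g\calE(0)$ and $\Sigma T_j(S^{hU}\wedge\Theta_hC)(0)$. Both of these come from polynomial functors of degree $\leq g$. So for $j\geq g$ the tower of fibers is constant. Calling its value $P$, we have fiber sequences
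\[
\Sigma T_j\psi_h(0)\longrightarrow P\longrightarrow A_{g,j},\qquad j\geq g,
\]
compatible as $j$ varies.

For $j=2g$ the first map factors through $\Sigma T_g\psi_h(0)$, so it is null by the first part of Theorem~\ref{th:null}. Hence the underlying spectrum of $P$ is a retract of $A_{g,2g}$. By Corollary~\ref{c:poly}, $P$ is $(2-5g)$-connective.

By the second part of Theorem~\ref{th:null}, the tower $T_j\psi_h(0)$ has trivial limit after applying any exact functor on $O(h)$-spectra. Therefore
\[
\lim_jA_{g,j}\simeq P,\qquad\lim_j\,(S^{g\R^n}\wedge A_{g,j})_{hO(h)}\simeq(S^{g\R^n}\wedge P)_{hO(h)} .
\]
This proves both connectivity statements.

Finally, \eqref{eq:seq2} shows that $\Theta_hC\to\lim_jT_j\Theta^V_gF^{sm}(0)$ is an equivalence. This map factors through $\Theta_hC\to\Theta_gF^{top}$, which is an equivalence by Proposition~\ref{p:compare}. Now map the fiber sequence $\Theta_gF^{top}\to\Theta_g\Diff\to\Theta_g\Topo$ to the limit of the Taylor towers of~\eqref{eq:seq1} at $U=0$. The map is an equivalence on the first terms, and on the second terms by~\eqref{eq:stiefel}. So it is an equivalence on the third terms.
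\end{proof}

\subsection{Exchanging the limits}

For $g\geq1$ put $Y_g=\lim_jT_g^VX_j$. This functor is polynomial of degree $\leq g$, and $\Theta_gY_g\simeq\lim_jA_{g,j}$ by~\ref{O4}.

\begin{pro}\label{p:exchange}
Let $g\geq1$ and $n\geq6$. The map $F(-,0)^{(1)}(\R^n)\to Y_g^{(1)}(\R^n)$ induces an isomorphism on $\pi_q$ for $1\leq q\leq(g+1)(n-5)+1$. Moreover, $A_g(0)\to\lim_jA_{g,j}$ is an equivalence.
\end{pro}

\begin{proof}
Put $Y=\lim_gY_g$. By Corollary~\ref{c:poly} one has $\Omega X_j\simeq\lim_g\Omega T^V_gX_j$. Together with Proposition~\ref{p:conv}, this shows that $\Omega F(V,0)\simeq\Omega Y(V)$ for $v\geq3$. So we may replace $F(-,0)$ by $Y$.

For $i\geq2$, the fiber of $Y_i^{(1)}(\R^n)\to Y_{i-1}^{(1)}(\R^n)$ over the base point is
\[
\lim_j\,(D_iX_j)^{(1)}(\R^n)\simeq\Omega^\infty\lim_j\,(S^{i\R^n}\wedge A_{i,j})_{hO(i-1)},
\]
by~\ref{O4}. By Proposition~\ref{p:P}(i) it is $(i(n-5)+2)$-connective. Since $n\geq6$, these bounds increase to infinity with $i$. Hence, for $N=\fib(Y\to Y_g)$, the space $N^{(1)}(\R^n)$ is $((g+1)(n-5)+2)$-connective. The first claim follows from the long exact sequence.

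For $g=1$ this estimate gives $\Theta_1N\simeq0$ directly. For $g\geq2$ it says that $\sR N(\R^n)$ is $(gn-c)$-connective for a constant $c$. Then $\Theta_gN\simeq\Theta_{g-1}\sR N\simeq0$ by~\ref{O1}. In both cases $\Theta_gY\simeq\Theta_gY_g$, which is the second claim.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Main Theorem~\ref{th:main2}]
Consider the maps $\Theta_g\Topo\to A_g(0)\to\lim_jA_{g,j}$. The second is an equivalence by Proposition~\ref{p:exchange}. The composite is an equivalence of $(2-5g)$-connective spectra by Proposition~\ref{p:P}(ii). The map $\Theta_g\Bt\to\Theta_g\Ba$ is the suspension of the first.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{th:main1}]
By Proposition~\ref{p:exchange} one has $\Theta_1\Ba\simeq\Sigma\lim_jA_{1,j}$. Since $\Theta_1BO=\bS$, formula~\eqref{eq:stiefel} and Proposition~\ref{p:first} give compatible cofiber sequences
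\[
\bS\longrightarrow\Sigma A_{1,j}\longrightarrow T_j\bW(0),\qquad j\geq1.
\]
Pass to the limit, and apply Theorem~\ref{th:TC} and the last statement of Proposition~\ref{p:first}. We get a map of cofiber sequences
\[
\begin{array}{ccccc}
\bS&\longrightarrow&\Theta_1\Bt&\longrightarrow&\Wh(*)\\
\|&&\downarrow&&\downarrow{\scriptstyle\mathrm{trc}}\\
\bS&\longrightarrow&\Theta_1\Ba&\longrightarrow&\Wh^{\TC}(*).
\end{array}
\]
By~\ref{K1}, $T_1\bW$ is trivial. So the projection $\Theta_1\Ba\to\Sigma A_{1,1}\simeq\bS$ splits the lower sequence, and its composite with the middle arrow splits the upper one. With these splittings the middle arrow becomes~\eqref{eq:split}, which is the cyclotomic trace $K(\bS)\to\TC(\bS)$.

Since $Y_1$ is polynomial of degree at most one, $Y_1^{(1)}(\R^n)\simeq\Omega^\infty\Sigma^{n-1}\TC(\bS)$. For $q\geq1$, the group $\pi_qF(-,0)^{(1)}(\R^n)$ is $\pi_{q+1}(\Aut(E_{n+1})/\Aut(E_n))$. Proposition~\ref{p:exchange} with $g=1$ gives an isomorphism for $1\leq q\leq2n-9$, which is the stated range.
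\end{proof}

\begin{rmk}\label{r:zeroth}
The same argument would apply to $\colim_nB\Aut(E_n)$ if one could control the limits of the towers $(S^{g\R^n}\wedge A_{g,j})_{hO(g)}$. For $g\geq 2$, Theorem~\ref{th:null} only gives equivariance for the subgroup $O(g-1)$, because Lemma~\ref{l:absorb} is a statement about concordances. For $g=1$ one would need to know the $O(1)$-action on the tower. This is why our results concern the derivatives of positive degree.
\end{rmk}

\appendix

\section{Proof of Lemma~\ref{l:desusp}}\label{s:app}

For $G\colon\calJ\to\Sp$, let $QG$ be the cofiber of the unit $G\to\sR\sS G$, and let $\delta\colon QG\to\Sigma G$ be the connecting map. By~\ref{O4} one has
\[
\sR\sS G(V)\simeq\fib\bigl(G(V)\to\Sigma G(V\oplus\R)\bigr),
\]
and the projection to $G(V)$ is a retraction of the unit. Hence
\begin{equation}\label{eq:Q}
QG(V)\simeq G(V\oplus\R)\quad\text{for each }V.
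\end{equation}

Suppose that $\sS G$ is polynomial of degree $\leq n+1$. Then $\sR\sS G$ is polynomial of degree $\leq n$. So $\sR^{n+1}\delta$ is an equivalence, and $\sS\sR\sS G$ is polynomial of degree $\leq n+1$. By the triangle identity, $\sS QG$ is a retract of $\sS\sR\sS G$. Thus $QG$ satisfies the same hypothesis as $G$. Iterating, we find that
\begin{equation}\label{eq:iter}
\sR^{n+1}Q^rG\longrightarrow\Sigma^r\sR^{n+1}G
\end{equation}
is an equivalence for every $r$.

Fix $V$. Let $G\to\overline G$ be the quotient functor that agrees with $G$ in dimensions $\leq v+n+1$ and vanishes in higher dimensions. The spectrum $\sR^{n+1}G(V)$ depends only on the values of $G$ in dimensions $\leq v+n+1$. So $\sR^{n+1}G(V)\to\sR^{n+1}\overline G(V)$ is an equivalence. On the other hand, $Q^r\overline G\simeq0$ for $r>v+n+1$, by~\eqref{eq:Q}. The map~\eqref{eq:iter} is natural in $G$, so for such $r$ it is null at $V$. It is also an equivalence, and therefore $\sR^{n+1}G(V)\simeq0$. Since $V$ was arbitrary, $G$ is polynomial of degree $\leq n$. \hfill$\square$

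\end{document}
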